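# Existence and Nonlinear Stability of Spiral Waves in Infinite Lattices of Kuramoto Oscillators with Phase Shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by the stability problem for spiral waves in oscillatory media, we study identical Kuramoto oscillators with a phase shift $\varphi$ on the infinite square lattice. Rotating waves on this lattice have been constructed for odd coupling, where their arms are straight and they emit no waves. We treat the non-odd case by an idea from the analysis of lossy power networks: for cohesive phases, differences of solutions obey a consensus protocol. For every $0<\varphi\le\pi/12$ we prove that there is a one-armed Archimedean spiral wave, unique in a natural class, and we determine its asymptotic shape. Its wavenumber is $\exp(-(\pi/2+o(1))/\varphi)$ as $\varphi\to0$. The spiral is nonlinearly stable under all small bounded perturbations, without any localization or symmetry assumption. Perturbed solutions converge exponentially to a phase translate of the spiral on discs that expand linearly in time. The same holds for the second-order swing equations with small inertia.

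## I. Introduction

Spiral waves appear in chemical reactions, cardiac tissue and neural populations. A spiral consists of a core, around which the phase winds once, and a train of waves that the core sends into the medium. Spirals are very robust in experiments and simulations, but this robustness has been hard to prove.

For reaction–diffusion equations of $\lambda$–$\omega$ type, spirals were constructed by Greenberg [1] and by Kopell and Howard [2]. Hagan [3] found by formal asymptotics that their wavenumber is exponentially small in the twist parameter, and this was proved in [4]. Sandstede and Scheel [5] developed the spectral theory of spirals. Nonlinear stability is known for localized rotating patterns [6] and for one-dimensional sources [7], in both cases under spectral hypotheses. We are not aware of a differential equation on an unbounded planar domain, continuous or discrete, in which a spiral with non-zero wavenumber has been proved nonlinearly stable.

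The basic discrete model is a square lattice of phase oscillators. Paullet and Ermentrout [8] proved that finite arrays with odd coupling have stable rotating waves. Bramburger constructed such waves on the infinite lattice [9] and proved algebraic decay of small localized perturbations [10]. These are the results closest to ours. The waves they concern have zero wavenumber. Curved arms appear in simulations once the coupling has an even part, such as a phase shift [8], [11]. To our knowledge, both the existence and the stability of these spirals on the infinite lattice have remained open.

Phase shifts also model losses in power networks. Dörfler and Bullo [12] handle them without an energy function. They first confine the phase differences to less than $\pi/2-\varphi$, so that the differentiated dynamics form a directed consensus protocol, to which the contraction property [13] applies. They then pass from first-order to overdamped second-order dynamics. We apply this strategy to spirals.

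This paper makes three contributions. First, we prove existence and uniqueness of a spiral for an explicit range of phase shifts, and we identify its far field. A spiral cannot be phase cohesive in the sense of [12], because the phase winds around the core. We show that cohesiveness fails on only four edges.

Second, we prove nonlinear stability, with no spectral hypothesis, under perturbations that are merely bounded. The four exceptional edges carry negative weights, but on each symmetry class they act as a purely imaginary potential. The outgoing waves produce a spectral gap in a weighted norm, and the contraction property supplies the uniform bound that this norm lacks.

Third, we prove that the wavenumber obeys Hagan's exponential law.

*Paper Organization:* Section II introduces the model, and Section III states the main result. Section IV constructs the spiral, Section V proves uniqueness and stability, and Section VI determines the wavenumber. Section VII concludes the paper.

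*Lattice notation:* Let $\Lambda=\{x_1+\mathrm ix_2: x_1,x_2\in\mathbb Z+\frac12\}$ and $\Lambda_N=\{x\in\Lambda:|x_1|,|x_2|<N\}$. The letters $e,f$ denote directions in $\{\pm1,\pm\mathrm i\}$, and $y\sim x$ means $|y-x|=1$. The *core* is the set $\Lambda_1$ of four sites. The four edges within the core are *core edges*, and all others are *regular*. The regular edges connect $\Lambda$, and also each $\Lambda_N$ with $N\ge2$. A primed sum $\sum'_y$ runs over the neighbors joined to $x$ by regular edges. A function $u$ is *symmetric* if $u_{\mathrm ix}=u_x$. Constants $C,c>0$ may change from line to line.

*Phase differences:* For $y\sim x$ let $a_{xy}=\operatorname{Arg}(y/x)$, so that $|a_{xy}|\le C/|x|$. For real $u$, the phase differences of $\arg x+u_x$ are
$$s_{xy}=s_{xy}(u)=a_{xy}+u_y-u_x,\qquad s^f_x=s_{x,x+f}.$$
They sum to zero around every unit square other than the core. Hence
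$$s^f_{x+e}-s^f_x=s^e_{x+f}-s^e_x \tag{1}$$
for all $e,f$, unless $x,x+e,x+f,x+e+f$ are the four core sites. If $u$ is symmetric, then $s_{x,\pm\mathrm ix}=\pm\pi/2$ on the core.

*Review of the consensus protocol:* On a countable index set, let $z(t)\in\ell^\infty$ solve $\dot z_x=\sum_yw_{xy}(t)(z_y-z_x)+r_x(t)$, where $w_{xy}\ge0$ and $\sum_yw_{xy}\le\beta$. The *contraction property* is the estimate
$$\|z(t)\|_\infty\le\|z(0)\|_\infty+\int_0^t\|r(\tau)\|_\infty\,d\tau. \tag{2}$$
It follows from Gronwall's lemma applied to $\exp(\beta t)z$, whose system matrix is non-negative with row sums $\beta$.

## II. Models and Problem Setup

### A. The Oscillator Lattice

Consider identical oscillators with inertia $M\ge0$, damping $D>0$, coupling $K>0$ and phase shift $\varphi$:
$$M\ddot\theta_x+D\dot\theta_x=\omega-K\sum_{y\sim x}\sin(\theta_x-\theta_y+\varphi),\qquad x\in\Lambda.$$
For $M=0$ this is the Kuramoto–Sakaguchi lattice. For $M>0$ these are the swing equations of a lossy grid. We pass to the frame rotating with frequency $(\omega-4K\sin\varphi)/D$ and measure time in units of $D/(K\cos\varphi)$. This gives
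$$\epsilon\ddot\theta_x+\dot\theta_x=\sum_{y\sim x}H(\theta_y-\theta_x),\qquad H(s)=\sin s+q(1-\cos s), \tag{3}$$
with $q=\tan\varphi$ and $\epsilon=MK\cos\varphi/D^2$.

Throughout, $0\le\varphi\le\pi/12$, that is, $0\le q\le2-\sqrt3$. Since $H'(s)=\cos(s-\varphi)/\cos\varphi$, we have $|H'|,|H''|\le5/4$ everywhere, $H'>0$ for $|s|<5\pi/12$, and $H'\ge1/4$ for $|s|\le\pi/3$.

The plane wave with wave vector $p$ has frequency
$$h(p)=\sum_fH(p\cdot f)=2q(2-\cos p_1-\cos p_2).$$
The function $h$ is convex on $Q=[-\pi/2,\pi/2]^2$.

### B. Spiral Waves

A *spiral wave* is a pair $(\Omega,u)$, with $\Omega\in\mathbb R$ and $u:\Lambda\to\mathbb R$, such that
$$\theta^*_x(t)=\Omega t+\arg x+u_x$$
solves (3) and the following conditions hold:

1. **symmetry:** $u$ is symmetric and vanishes on the core;
2. **phase cohesiveness:** $|s_{xy}(u)|\le\pi/3$ on every regular edge; and
3. **radiation condition:** $u$ is bounded above.

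The last condition excludes waves that are driven from infinity. The definition does not involve $\epsilon$.

### C. Review of the Classic Analysis

For $q=0$, the coupling is odd and the linearization is a symmetric Laplacian with non-negative weights. The constructions in [8], [9] use reflection symmetry, and the stability proof in [10] uses heat kernel bounds for reversible random walks.

For $q>0$ the reflection symmetry is lost, the frequency is unknown, and the linearization is non-symmetric with some negative weights. The problem is also not a regular perturbation of the case $q=0$. We will see that $u$ is bounded for $q=0$, whereas it decreases linearly for every $q>0$.

## III. Main Result

**Theorem III.1 (Stable spiral waves).** *Let $0<\varphi\le\pi/12$. Then the following statements hold for the lattice (3).*

1. **Existence and uniqueness:** *There is exactly one spiral wave $(\Omega,u)$, and $\Omega>0$.*

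2. **Archimedean shape:** *Let $Z=\{p\in Q:h(p)\le\Omega\}$ and $\rho(x)=\max_{p\in Z}p\cdot x$. Then*
$$u_x=-\rho(x)+o(|x|)\qquad\text{as }|x|\to\infty.$$
*The wavenumber $k=\rho(1)$ along the axes lies in $(0,\pi/3]$ and satisfies $\Omega=2q(1-\cos k)$.*

3. **Wavenumber selection:** $\lim_{\varphi\downarrow0}\varphi\log k=-\pi/2$.

4. **Nonlinear stability:** *There is $\epsilon^*>0$ such that for every $\epsilon\in[0,\epsilon^*)$ there are $\delta_0,\nu,c,C>0$ with the following property. If $\theta^*+\xi$ solves (3) and*
$$\delta:=\|\xi(0)\|_\infty+\epsilon\|\dot\xi(0)\|_\infty\le\delta_0,$$
*then there is $\xi_\infty\in\mathbb R$ with $|\xi_\infty|\le C\delta$ such that*
$$|\xi_x(t)-\xi_\infty|\le C\delta\min\{1,\exp(c|x|-\nu t)\}\qquad\text{for all }x\in\Lambda,\ t\ge0. \tag{4}$$

The proof is completed at the end of Section VI.

**Remark III.2 (Physical interpretation).** The arms are the curves on which $\arg x+u_x$ is constant. Their successive turns have asymptotic mean spacing $2\pi/k$ along the axes. The core acts as a pacemaker and imposes its frequency on the whole lattice. By (4), a small disturbance stays small everywhere and is expelled from a disc whose radius grows linearly in time. □

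**Remark III.3 (Other signs).** The map $x\mapsto\bar x$ reverses the winding, and $\theta\mapsto-\theta$ reverses both the winding and the sign of $\varphi$. The theorem therefore yields stable spirals of both chiralities for $0<|\varphi|\le\pi/12$. The constant $\pi/12$ comes from the proof of Theorem IV.1 and is not claimed to be optimal. □

## IV. Phase Cohesiveness and Existence of the Spiral

Let $\hat H$ equal $H$ on $[-\pi/3,\pi/3]$ and continue with slope $1$ outside this interval. All slopes of $\hat H$ lie in $[1/4,5/4]$. We have $\hat H=S+qE$, where $S$ is odd with slopes at least $1/2$, and $E$ is even with $0\le E\le1/2$ and $E(s)=1/2$ for $|s|\ge\pi/3$. Define
$$\mathcal F_x(u)=\sum\nolimits'_y\hat H(s_{xy}(u))+2q\,\mathbf 1_{\Lambda_1}(x).$$
Note that $H(\pi/2)+H(-\pi/2)=2q$. Hence, for symmetric and phase cohesive $u$, the function $\theta^*$ solves (3) if and only if $\mathcal F(u)\equiv\Omega$.

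Monotonicity of $\hat H$ gives the *comparison principle*. If $u-\tilde u$ attains its maximum at $x$, then $\mathcal F_x(u)\le\mathcal F_x(\tilde u)$. Equality requires that the maximum is also attained at all regular neighbors of $x$.

### A. Finite Arrays

On $\Lambda_N$ we omit the edges that leave the array, or equivalently set $s=0$ on them.

**Theorem IV.1 (Phase cohesiveness uniformly in the size).** *For $0\le q\le2-\sqrt3$ and $N\ge2$, there are $\Omega_N\ge0$ and a symmetric function $u^N$ on $\Lambda_N$, vanishing on the core, such that $\mathcal F(u^N)\equiv\Omega_N$ and $|s_{xy}|<\pi/3$ on all regular edges. If $q=0$, then $\Omega_N=0$ and $|u^N|\le\pi/2$.*

*Proof. Existence.* Given a symmetric $v$ of mean zero, put
$$b_x=q\sum\nolimits'_yE(s_{xy}(v))+2q\mathbf 1_{\Lambda_1}(x)\ge0.$$
Among functions of mean zero, let $u=T(v)$ minimize the strongly convex functional
$$\sum_{\{x,y\}\text{ regular}}\int_0^{s_{xy}(u)}S(\tau)\,d\tau-\sum_xb_xu_x .$$
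The minimizer is unique, hence symmetric. It satisfies $\sum'_yS(s_{xy}(u))+b_x\equiv\Omega_N$, where $\Omega_N\ge0$ is the mean of $b$. The map $T$ is continuous with bounded range, so Brouwer's theorem gives a fixed point. We add a constant to make it vanish on the core.

*Cohesiveness.* Let $m$ be the maximum of $s_{xy}$ over oriented regular edges, and suppose that $m\ge\pi/3$. Choose a regular edge $(x,y)$ with $y=x+e$ and $s_{xy}=m$. By moving along its line, we may assume that $(y,y+e)$ is not another such edge. Then:

- $s^{-e}_y=-m\le s^{-e}_x$;
- $s^e_y<m$ if $y$ is not in the core; and
- by (1), $s^f_y\le s^f_x$ for $f\perp e$, unless $x+f$ and $y+f$ are joined by a core edge with $s_{x+f,y+f}=\pi/2$.

In each of three cases we contradict $\mathcal F_y=\mathcal F_x$.

*Case 1: neither $x$ nor $y$ is in the core.* The inequalities above give $\mathcal F_y<\mathcal F_x$ unless the exception occurs. In that event, after a rotation, $x=(3-\mathrm i)/2$ and $y=(3+\mathrm i)/2$. By (1), $s^{-1}_y-s^{-1}_x=\pi/2-m$.

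Since $y+\mathrm i=\mathrm i(x-\mathrm i)$, the three phase differences along the segment from $x-\mathrm i$ to $y+\mathrm i$ sum to $\pi/2$. Hence also $s^{\mathrm i}_y-s^{-\mathrm i}_x=\pi/2-m$. Together with $s^1_y\le s^1_x$, this gives
$$\mathcal F_y-\mathcal F_x\le\hat H(-m)-\hat H(m)+2\cdot\tfrac54\cdot\tfrac\pi6\le-\sqrt3+\tfrac{5\pi}{12}<0.$$

*Case 2: $x$ is in the core.* Let $f$ be the direction of the other regular edge at $x$. Then $\mathcal F_x=2q+\hat H(m)+\hat H(s^f_x)$. From $s^e_y<m$, $s^f_y\le s^f_x$ and $s^{-f}_y\le m$ we obtain
$$\mathcal F_y-\mathcal F_x<\hat H(-m)+\hat H(m)-2q=-q\le0.$$

*Case 3: $y$ is in the core.* Let $f$ be the direction of the other regular edge at $y$. Then
$$0\le\Omega_N=\mathcal F_y=2q+\hat H(-m)+\hat H(s^f_y).$$
Thus $\hat H(s^f_y)\ge(\sqrt3-5q)/2>0$, and so $s^f_y>0$.

The quarter turn that takes $f$ to $-e$ maps the edge $(y,y+f)$ to $(y-f,x-f)$. By symmetry,
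$$s^{-f}_x=s_{xy}+s_{y,y-f}+s_{y-f,x-f}>m-\pi/2\ge-\pi/6 .$$
Using $s_x^{-e}\ge-m$ and $s^f_x\ge s^f_y$, we conclude that
$$\mathcal F_y-\mathcal F_x<2q-H(\pi/3)-H(-\pi/6)=\tfrac12\big((\sqrt3+1)q-(\sqrt3-1)\big)\le0.$$

Hence $m<\pi/3$.

*The case $q=0$.* Here $b=0$, so $\Omega_N=0$, and the solution vanishing on the core is unique by strict convexity. The function $x\mapsto-u^N_{\bar x}$ is also such a solution, so $u^N_{\bar x}=-u^N_x$. By symmetry, $u^N$ vanishes on the diagonals.

In the sector $|x_2|\le x_1$, the function $\psi=\operatorname{Arg}x+u^N$ equals $\pm\pi/4$ on the diagonals and satisfies $\sum_yS(\psi_y-\psi_x)=0$ elsewhere. The maximum principle gives $|\psi|\le\pi/4$, and hence $|u^N|\le\pi/2$. ∎

### B. The Infinite Lattice

The functions $u^N$ are uniformly Lipschitz, and the numbers $\Omega_N$ are bounded. Along a subsequence they converge pointwise to a symmetric, phase cohesive solution of $\mathcal F(u)\equiv\Omega$ on $\Lambda$. For $q=0$ we denote the limit by $u^0$. It has frequency zero and satisfies $|u^0|\le\pi/2$, and it is a rotating wave of the kind found in [9]. From now on, $q>0$.

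**Theorem IV.2 (Existence).** *Every symmetric, phase cohesive solution of $\mathcal F(u)\equiv\Omega$ on $\Lambda$ has $\Omega>0$. Every limit of the finite-array solutions is a spiral wave.*

*Proof.* Let $J_n=q\sum_{x\in\Lambda_n}\sum_{y\sim x}(1-\cos s_{xy})$. The core edges give $J_n\ge8q$. Summing the equation over $\Lambda_n$ yields
$$4n^2\Omega=J_n+\sum_{x\in\Lambda_n,\ y\notin\Lambda_n,\ y\sim x}\sin s_{xy},$$
where the last sum has $8n$ terms. Letting $n\to\infty$ shows that $\Omega\ge0$.

Suppose that $\Omega=0$. Then $J_n\le8n$. The Cauchy–Schwarz inequality and $\sin^2s\le2(1-\cos s)$ give $J_n^2\le16n(J_{n+1}-J_n)/q$. These two bounds imply
$$\frac1{J_n}-\frac1{J_{n+1}}\ge\frac q{32n}.$$
This is impossible because the harmonic series diverges. Thus $\Omega>0$.

If $u^N$ attains its maximum at a site $x$ outside the core, then $\Omega_N\le\sum_y\hat H(a_{xy})\le C/|x|$. Along the subsequence, $\Omega_N\to\Omega>0$, so the maxima are attained in a fixed bounded set. The functions $u^N$ are therefore uniformly bounded above, and so is their limit. ∎

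### C. The Far Field

**Theorem IV.3 (Shape).** *Every spiral wave satisfies statement 2) of Theorem III.1.*

*Proof.* We use smooth test functions, as in the theory of monotone schemes [14]. Let $\eta>0$ be small. Suppose that $u-\phi$ has a maximum at a site $x$ with $|x|\ge1/\eta$, and that $|D^2\phi|\le C\eta$ within distance one of $x$. Put $P=\nabla\phi(x)$. Then $-\pi/3\le s^f_x\le P\cdot f+C\eta$ for all four directions $f$. Hence $\|P\|_\infty\le\pi/3+C\eta$, and
$$P\in Q,\qquad \Omega\le h(P)+C\eta. \tag{5}$$
At a minimum we obtain in the same way
$$P\in Q,\qquad\Omega\ge h(P)-C\eta. \tag{6}$$
The set $Z=-Z$ is a compact convex neighborhood of $0$, so $\rho$ is a norm. Fix $\mu\in(0,1)$.

*Upper bound.* Let $p\in(1-\mu)Z$, and choose $\kappa>0$ such that $(1-\mu)Z$ contains the closed disc of radius $\kappa$. For $\sigma>0$ put
$$\phi(x)=\eta^{-1}\log\big(\exp(\eta\,p\cdot x)+\sigma\exp(\eta\kappa|x|)\big).$$
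Its gradient is a convex combination of $p$ and $\kappa x/|x|$, so $h(\nabla\phi)\le(1-\mu)\Omega$. Moreover, $|D^2\phi|\le C(\eta+1/|x|)$ uniformly in $\sigma$.

By the radiation condition, $u-\phi$ attains its maximum. For small fixed $\eta$, (5) forces the maximum into $|x|<1/\eta$. Since $\phi\ge p\cdot x$, the maximum value is bounded above independently of $\sigma$. Letting $\sigma\to0$ gives $u_x\le p\cdot x+C_p$. Taking finite nets of vectors $p$ and letting $\mu\to0$, we obtain $u_x\le-\rho(x)+o(|x|)$.

*Lower bound.* Mollifying $\rho$ on a large scale gives a smooth convex function $\tilde\rho$ with $|D^2\tilde\rho|\le\eta$ and $\tilde\rho-\rho$ bounded. Put $\phi=-(1+2\mu)\tilde\rho-\sigma|x|^2$ with $0<\sigma\le\eta$. Since $u$ is Lipschitz, $u-\phi$ attains its minimum at some $x$. If $|x|$ exceeds a constant independent of $\sigma$, convexity gives
$$-P\cdot x\ge(1+2\mu)(\tilde\rho(x)-\tilde\rho(0))>(1+\mu)\rho(x).$$
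Then $P/(1+\mu)\in Q\setminus Z$, and convexity of $h$ yields $h(P)>(1+\mu)\Omega$. This contradicts (6) for small $\eta$. The minimum therefore lies in a fixed bounded set. Letting $\sigma\to0$ gives $u\ge-(1+2\mu)\rho-C_\mu$.

Finally, cohesiveness along a horizontal row gives $k\le\pi/3$. Since $k=\max\{p_1:p\in Z\}<\pi/2$, we have $h(k,0)=\Omega$. ∎

## V. Stability Analysis

Fix a spiral wave $(\Omega,u)$. The linearized coupling is
$$(L\xi)_x=\sum_{y\sim x}H'(s_{xy})(\xi_y-\xi_x).$$
Let $L_0$ be the same sum restricted to regular edges. Its weights lie in $[1/4,5/4]$. Since $H'(\pm\pi/2)=\pm q$,
$$(L\xi)_x=(L_0\xi)_x+q\,\mathbf 1_{\Lambda_1}(x)(\xi_{\mathrm ix}-\xi_{-\mathrm ix}). \tag{7}$$

### A. Outward Transport and Uniqueness

The next lemma expresses that the spiral transports perturbations outward. It is a drift condition of Foster–Lyapunov type [15]. To prove it, we correct $u$ by a convex function of its gradient, in the manner of Bernstein's method.

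**Lemma V.1 (Drift).** *There are $R\ge3$ and a symmetric function $v\le0$ such that $v-u$ is bounded and $(Lv)_x\ge\Omega/2$ for $|x|\ge R$.*

*Proof.* Let $|x|\ge3$. Denote the common value of the two sides of (1) by $d^{ef}_x$, and put $d_x=(\sum_{e,f}(d^{ef}_x)^2)^{1/2}$.

The function $G(s)=sH'(s)-H(s)$ satisfies
$$G(s)+G(-s)=2q(s\sin s+\cos s-1)\ge0\qquad\text{for }|s|\le\pi/3.$$
Since $s^{-e}_x=-s^e_x-d^{e,-e}_x$, it follows that
$$(Lu)_x=\Omega+\sum_fG(s^f_x)-\sum_fH'(s^f_x)\,a_{x,x+f}\ge\Omega-C_1d_x-C_1/|x|. \tag{8}$$

Subtracting the equations at $x+e$ and at $x$ gives
$$\sum_f\big(H(s^f_x+d^{ef}_x)-H(s^f_x)\big)=0. \tag{9}$$
We claim that, with $A=100$ and for $s,s+d\in[-\pi/3,\pi/3]$,
$$H'(s)(\exp(Ad)-1)-A\big(H(s+d)-H(s)\big)\ge d^2. \tag{10}$$
If $Ad\ge-16$, we use Taylor's formula for $H$ and the inequality $\exp(z)-1-z\ge z^2/20$, valid for $z\ge-16$. The left-hand side is then at least $(A^2/80-A)d^2\ge d^2$. If $Ad<-16$, it is at least $-5/4+A|d|/4\ge A|d|/8\ge d^2$. This proves (10).

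The function $\Gamma_x=\sum_e\exp(A(s^e_x+\pi/3))$ is bounded and symmetric. By (9) and (10),
$$(L\Gamma)_x=\sum_e\exp(A(s^e_x+\pi/3))\sum_fH'(s^f_x)\big(\exp(Ad^{ef}_x)-1\big)\ge d_x^2 .$$
Let $v=u+(C_1^2/\Omega)\Gamma-C$, with $C$ so large that $v\le0$. Since $C_1^2d_x^2/\Omega-C_1d_x\ge-\Omega/4$, inequality (8) gives $(Lv)_x\ge3\Omega/4-C_1/|x|$. ∎

**Theorem V.2 (Uniqueness).** *There is only one spiral wave.*

*Proof.* Let $(\Omega,u)$ and $(\Omega',u')$ be spiral waves with $\Omega'\ge\Omega$. Put $u^\sigma=u-\sigma v$. For small $\sigma>0$, its phase differences on regular edges lie in the interval where $H$ is increasing, and
$$\sum_{y\sim x}H(s_{xy}(u^\sigma))\le\Omega-\sigma\Omega/2+C\sigma^2<\Omega'\qquad\text{for }|x|\ge R.$$
Therefore $u'-u^\sigma$ has no maximum in $|x|\ge R$.

By Theorem IV.3 and $\Omega'\ge\Omega$, we have $u'-u^\sigma\le-\sigma\rho+o(|x|)$. Thus the maximum exists and lies in $|x|<R$. Letting $\sigma\to0$ shows that $u'-u$ attains its supremum. The comparison principle gives $\Omega'=\Omega$ and shows that $u'-u$ is constant. This constant is zero because both functions vanish on the core. ∎

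### B. The Spectral Gap

Let $W=\exp(-\eta v)\ge1$. Since $v$ has bounded increments,
$$(LW)_x\le(-\eta\Omega/2+C\eta^2)W_x\qquad\text{for }|x|\ge R,\ 0<\eta\le1.$$
Fix $\eta$ so small that
$$L_0W\le-cW\quad\text{and}\quad L_0(W^2)<0\qquad\text{for }|x|\ge R. \tag{11}$$
By Theorem IV.3, $W_x\to\infty$ as $|x|\to\infty$. Also, $W_x\le\exp(C|x|)$, and $W_y/W_x$ is bounded for $y\sim x$.

Let $X$ be the Banach space of complex functions with finite norm $\sup_x|\xi_x|/W_x$, and let $Y$ be its quotient by the constants. The operator $L$ is bounded on $X$ and annihilates constants. It therefore induces a bounded operator $L_Y$ on $Y$. Exponential weights of this kind are classical for traveling waves [16] and are used for spirals in [5].

**Theorem V.3 (Spectral gap).** *There is $\gamma>0$ such that the spectrum of $L_Y$ lies in $\{\operatorname{Re}\lambda\le-\gamma\}$.*

*Proof. A Liouville property.* Every real $\xi\in X$ with $L_0\xi\ge0$ is constant. Indeed, for $\sigma>0$ the function $\xi-\sigma W^2$ attains its maximum, and by (11) it does so in $|x|<R$. Letting $\sigma\to0$ shows that $\xi$ attains its supremum. The inequality $L_0\xi\ge0$ propagates the maximum along all regular edges.

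*Reduction to eigenvalues.* For large $\beta$, the operator $L_1=L_0-\beta\mathbf 1_{\{|x|<R\}}$ satisfies $L_1W\le-cW$ everywhere. For large $\beta'$, the matrix $L_1+\beta'I$ is non-negative, so its norm on $X$ is at most $\beta'-c$. Thus $L_1-\lambda$ is invertible for $\operatorname{Re}\lambda\ge0$.

Since $L-L_1$ has finite rank, $L-\lambda$ is Fredholm of index zero for these $\lambda$, and so is $L_Y-\lambda$. The spectrum of $L_Y$ is compact. It therefore suffices to show that, for $\operatorname{Re}\lambda\ge0$, every $\xi\in X$ for which $(L-\lambda)\xi$ is a constant $b$ is itself constant.

If $\lambda\neq0$, we add a constant to $\xi$ to make $b=0$. Suppose that $\lambda=0$ and $b\ne0$. Averaging $\operatorname{Re}(\xi/b)$ over the four quarter turns gives a real symmetric $\tilde\xi\in X$. By (7) it satisfies $L_0\tilde\xi\equiv1$, which contradicts the Liouville property. Hence we may assume $L\xi=\lambda\xi$.

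*Exclusion of eigenvalues.* The quarter turn preserves $X$ and commutes with $L$. After decomposing $\xi$, we may assume that $\xi\ne0$ and $\xi_{\mathrm ix}=\zeta\xi_x$ with $\zeta^4=1$. The core term in (7) is then $2\mathrm iq(\operatorname{Im}\zeta)\xi_x$, a purely imaginary multiple of $\xi_x$. Multiplying the eigenvalue equation by $\bar\xi_x$ and taking real parts gives
$$0\le\operatorname{Re}\lambda\,|\xi_x|^2=\sum\nolimits'_yH'(s_{xy})\big(\operatorname{Re}(\bar\xi_x\xi_y)-|\xi_x|^2\big)\le|\xi_x|\,(L_0|\xi|)_x. \tag{12}$$
At zeros of $\xi$ we have $(L_0|\xi|)_x\ge0$ trivially. By the Liouville property, $|\xi|$ is constant. The sum in (12) then equals $-\frac12\sum'_yH'(s_{xy})|\xi_y-\xi_x|^2$, so $\xi$ is constant. ∎

**Remark V.4 (Finite arrays).** The eigenvalue argument also applies on $\Lambda_N$. For $\epsilon=0$, the waves of Theorem IV.1 are therefore exponentially stable up to a common phase, in a range of $\varphi$ that does not depend on $N$. By Theorem V.2, the whole sequence $(\Omega_N,u^N)$ converges to the spiral. □

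### C. Nonlinear Stability

**Theorem V.5 (Stability under bounded perturbations).** *Statement 4) of Theorem III.1 holds with $\epsilon^*=\min\{1/20,\ \gamma/\|L_Y\|^2\}$.*

*Proof.* The equation for $\xi$ is globally Lipschitz on $\ell^\infty$, so its solutions exist for all times. It can be written as
$$\epsilon\ddot\xi_x+\dot\xi_x=(L(t)\xi)_x:=\sum_{y\sim x}w_{xy}(t)(\xi_y-\xi_x),\qquad w_{xy}=\int_0^1H'\big(s_{xy}+\tau(\xi_y-\xi_x)\big)\,d\tau. \tag{13}$$
Let $\delta_1\le\pi/24$ be a small constant, and consider the maximal time interval on which $\|\xi\|_\infty\le\delta_1$. On this interval the weights of the regular edges lie in $[0,5/4]$. The operator $L(t)-L$ annihilates constants and has norm at most $C\delta_1$ on $X$, hence also on $Y$. The constants below may depend on $\varphi$ and $\epsilon$, but not on the length of the interval.

*Decay in the weighted norm.* The linear equation $\epsilon\ddot\xi+\dot\xi=L_Y\xi$ is exponentially stable. For $\epsilon=0$ this follows from Theorem V.3, because the generator is bounded.

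For $\epsilon>0$, a point $\mu$ can lie in the spectrum of the generator on $Y\times Y$ only if $\lambda=\epsilon\mu^2+\mu$ lies in the spectrum of $L_Y$. If also $\operatorname{Re}\mu\ge0$, then $|\operatorname{Im}\mu|\le|\lambda|$, and
$$\operatorname{Re}\lambda\ge-\epsilon(\operatorname{Im}\mu)^2\ge-\epsilon\|L_Y\|^2>-\gamma.$$
This contradicts Theorem V.3.

For small $\delta_1$, variation of constants and Gronwall's lemma now give $\|\xi(t)\|_Y\le C\delta\exp(-\nu t)$, for some $\nu>0$ with $\epsilon\nu<1$. In particular,
$$|\xi_y(t)-\xi_x(t)|\le C\delta\,W_x\exp(-\nu t)\qquad\text{for }y\sim x. \tag{14}$$

*Uniform bound.* Let $r(t)$ be the contribution of the core edges to the right-hand side of (13). By (14), $\|r(t)\|_\infty\le C\delta\exp(-\nu t)$. If $\epsilon=0$, then (13) is a consensus protocol on the regular edges with input $r$.

If $\epsilon>0$, we use the order-preserving structure of overdamped networks [17]. Put $z=\xi+2\epsilon\dot\xi$. Then
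$$\dot\xi_x=\frac{z_x-\xi_x}{2\epsilon},\qquad
\dot z_x=\Big(\frac1{2\epsilon}-2\sum\nolimits'_yw_{xy}\Big)(\xi_x-z_x)+2\sum\nolimits'_yw_{xy}(\xi_y-z_x)+2r_x .$$
All weights are non-negative because $\epsilon\le1/20$. This is a consensus protocol on two copies of $\Lambda$.

In both cases, the contraction property (2) gives $\|\xi(t)\|_\infty\le C\delta$. Choosing $\delta_0$ with $C\delta_0<\delta_1$ shows that the maximal interval is $[0,\infty)$.

*Convergence.* By (13) and (14), $|\epsilon\ddot\xi_x+\dot\xi_x|\le C\delta W_x\exp(-\nu t)$. Since $\epsilon\nu<1$, the same bound holds for $|\dot\xi_x|$. Each $\xi_x(t)$ therefore converges, and by (14) all limits equal one number $\xi_\infty$. Integration gives
$$|\xi_x(t)-\xi_\infty|\le C\delta W_x\exp(-\nu t).$$
Together with the uniform bound, this proves (4). ∎

## VI. Wavenumber Selection

**Theorem VI.1 (Exponentially small frequency shift).** *The frequency of the spiral satisfies $\lim_{q\downarrow0}q\log\Omega=-\pi$.*

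The barriers in the proof are modeled on the intermediate region of Hagan's expansion [3].

*Proof.* Fix $\alpha\in(0,\pi/8)$. We choose in turn large radii $R_1<R_2$ and a small $\sigma>0$, all depending only on $\alpha$. Then we take $q$ small.

*Radial functions.* Let $r=|x|$ and $\tau=\log r$. Let $U(r)$ satisfy $rU'(r)=-g(\tau)$, where $g'$ is locally Lipschitz. Suppose that $\beta\ge1$ bounds $|g|,|g'|,|g''|$ at radii within distance one of $r\ge2$. Then $\Theta=\arg x+U$ satisfies
$$\Delta\Theta=-g'/r^2,\qquad|\nabla\Theta|^2=(1+g^2)/r^2,\qquad|D^j\Theta|\le C\beta/r^j\quad(j=1,2,3).$$
Since $\hat H(s)=s+qs^2/2+O(|s|^3)$, Taylor's formula gives, uniformly in $q$,
$$r^2\mathcal F_x(U)=-g'+q(1+g^2)+O(\beta^3/r). \tag{15}$$

*Outer supersolution.* Let $\chi$ be a smooth, non-decreasing and eventually constant function on $[0,\infty)$ with $\chi(z)=\tan(\alpha+z)$ for $z\le\pi/2-2\alpha$. Let $U_+$ correspond to $g_+=\chi(q\tau)-r^{-1/2}$, and put $r_+=\exp((\pi/2-2\alpha)/q)$. By (15),
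$$r^2\mathcal F_x(U_+)=q(1+\chi^2-\chi')-\tfrac12r^{-1/2}+O_\alpha(qr^{-1/2}+r^{-1}).$$
The first term vanishes for $r\le r_+$. Hence $\mathcal F_x(U_+)<0$ for $R_1\le r\le r_+$, and
$$\mathcal F_x(U_+)\le C_\alpha r_+^{-2}\qquad\text{for all }r\ge R_1. \tag{16}$$
Moreover, $U_+=O(\log r)$ at infinity.

*Outer subsolution.* Put $\tilde q=(1-\alpha)q$, and let $g_*\in[1,1/\tilde q]$ be the larger root of $\tilde q(1+g_*^2)=g_*$. Define $g_0=\tan(\tilde q\tau-\alpha)$ up to the radius $r_-$ at which it reaches $g_*$, and $g_0=g_*r/r_-$ beyond. Then $g_0$ is $C^1$ in $\tau$, and
$$g_0'\le\tilde q(1+g_0^2),\qquad|g_0'|+|g_0''|\le C(1+|g_0|),\qquad\frac\pi{4q}\le\log r_-\le\frac{\pi/2+\alpha}{\tilde q}.$$
Let $U_-$ correspond to $g_-=g_0+r^{-1/2}$. Since $g_0\ge-1$, equation (15) gives for small $q$
$$r^2\mathcal F_x(U_-)\ge\alpha q(1+g_0^2)+\tfrac14r^{-1/2}-C(1+|g_0|)^3/r.$$
For $R_1\le r\le q^{-3}$ we have $|g_0|\le1$, and the second term dominates the third. For $r\ge q^{-3}$ we have $(1+|g_0|)/r\le Cq^2$, and half of the first term dominates the third. Therefore
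$$\mathcal F_x(U_-)\ge\frac{\alpha q(1+g_0^2)}{2r^2}\ge\frac{\alpha q}{2r_-^2}\qquad\text{for all }r\ge R_1. \tag{17}$$
Moreover, $U_-'\le-1/r_-$ for $r\ge r_-$.

*Inner barriers.* Let $\mathcal F^0$ denote the operator for $q=0$. Then $\mathcal F^0(u^0)=0$ and $0\le\mathcal F-\mathcal F^0\le3q$.

Put $\psi_x=8^{|x_1|+|x_2|}$. Every site has two regular neighbors with $\psi_y=8\psi_x$, and $0<\psi_y\le\psi_x$ at its other two neighbors. The slope bounds for $\hat H$ give
$$\pm\mathcal F_x^0(u^0\pm\sigma\psi)\ge\sigma\psi_x\big(2\cdot\tfrac74-2\cdot\tfrac54\big)\ge\sigma.$$
For $q<\sigma/3$, it follows that
$$\mathcal F(u^0-\sigma\psi)<0,\qquad\mathcal F(u^0+\sigma\psi)\ge\sigma. \tag{18}$$

*Gluing.* Enlarge $R_1$ so that $R_1^{-1/2}\le\alpha/4$, and choose $R_2$ with $\frac\alpha2\log\frac{R_2-2}{R_1+2}>4$. Choose $\sigma$ such that $|u^0\pm\sigma\psi|\le2$ for $r\le R_2$.

For small $q$, we have $g_+\ge\alpha/2$ and $g_-\le-\alpha/2$ on $[R_1,R_2]$. We can thus fix the additive constants so that $\pm U_\pm>2$ on $[R_1,R_1+2]$ and $\pm U_\pm<-2$ on $[R_2-2,R_2]$. Define
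$$\overline u=\begin{cases}u^0-\sigma\psi,&r<R_1,\\ \min\{u^0-\sigma\psi,\,U_+\},&R_1\le r\le R_2,\\ U_+,&r>R_2,\end{cases}
\qquad
\underline u=\begin{cases}u^0+\sigma\psi,&r<R_1,\\ \max\{u^0+\sigma\psi,\,U_-\},&R_1\le r\le R_2,\\ U_-,&r>R_2.\end{cases}$$
At each site, $\overline u$ equals one of its two constituents and is at most that constituent at the neighboring sites. The reverse inequality holds for $\underline u$. By monotonicity and (16)–(18), for small $q$,
$$\mathcal F(\overline u)\le C_\alpha r_+^{-2},\qquad\mathcal F(\underline u)\ge\frac{\alpha q}{2r_-^2}\qquad\text{on }\Lambda.$$

*Comparison.* By Theorem IV.3, $u-\overline u\to-\infty$ as $|x|\to\infty$. The comparison principle at its maximum gives $\Omega\le C_\alpha r_+^{-2}$.

For the lower bound, note that $\rho(x)\le\sqrt2\,k|x|$. If $\sqrt2\,k<1/r_-$, then $\underline u-u\to-\infty$, and comparison gives $\Omega\ge\alpha q/(2r_-^2)$. Otherwise $\Omega\ge qk^2/2\ge q/(4r_-^2)$. In either case,
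$$-\frac{\pi+2\alpha}{1-\alpha}\le\liminf_{q\downarrow0}q\log\Omega\le\limsup_{q\downarrow0}q\log\Omega\le-\pi+4\alpha .$$
Letting $\alpha\to0$ completes the proof. ∎

*Proof of Theorem III.1.* Statement 1) follows from Theorems IV.2 and V.2. Statements 2) and 4) are Theorems IV.3 and V.5. Since $qk^2/2\le\Omega\le qk^2$ and $q/\varphi\to1$, statement 3) follows from Theorem VI.1. ∎

## VII. Conclusions

We have shown that the infinite Kuramoto lattice with a phase shift $0<|\varphi|\le\pi/12$ carries an Archimedean spiral wave. The spiral selects its own wavenumber and is nonlinearly stable under small bounded perturbations, also in the presence of small inertia. The consensus structure enters twice. Applied to spatial translates, it gives phase cohesiveness and outward transport. Applied to perturbations, it gives the uniform bound that closes the nonlinear argument.

We have not determined the largest phase shift or inertia for which the spiral is stable, nor the prefactor in the wavenumber law. The nonlinear stability of spirals in reaction–diffusion equations is also not settled here. Amplitude variations destroy the contraction property, so that problem needs a different uniform bound in the far field.
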